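# Wrapped Fukaya categories of very affine varieties from tropical decompositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a degenerating family of smooth closed subvarieties of an algebraic torus, of any dimension and codimension, we show that the wrapped Fukaya category of the general fiber is the category of global sections of a constructible sheaf of categories on the tropicalization. The restriction maps are Viterbo functors. When the initial degenerations are smooth, the stalks are their wrapped Fukaya categories. When they are products of pairs of pants and tori, the sheaf is locally that of matrix factorizations on a toric Landau-Ginzburg model.

**Contents**

1. Introduction
2. Review of tropical geometry and Viterbo restriction
3. The wrapped Fukaya category of the very affine variety $X$
4. The Landau-Ginzburg mirror

Appendix A. Proof of descent for orthogonal subcategories

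## 1. Introduction

Homological mirror symmetry [Ko94] compares Fukaya categories with categories that come from algebraic geometry. For an affine variety, the symplectic invariant is the wrapped Fukaya category [AS10]. The mirror is typically a Landau-Ginzburg model, whose matrix factorizations can be glued from any Zariski open cover. Seidel [Se12] proposed that Fukaya categories have a matching gluing property, with a pair-of-pants decomposition playing the role of the cover. Lee [Le16] proved this for curves in $(\mathbb C^*)^2$ and identified two obstacles to a general theorem. Holomorphic discs pass from one piece to another, and the pieces need not be Liouville subdomains for any single Liouville form.

Tropical geometry decomposes a much larger class of varieties. Let $X$ be a one-parameter family of smooth closed subvarieties of $(\mathbb C^*)^N$. Its tropicalization is the support of a polyhedral complex $\Sigma$, and the part of the general fiber lying over a cell $\sigma$ is modeled on the initial degeneration $\operatorname{in}_\sigma X$. The family is called *schön* if all of these are smooth. Schön varieties are plentiful: every complex variety has a schön open subset [LQ11]. Their pieces can be far more complicated than pairs of pants.

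In Section 3 we prove the gluing property for all of these decompositions. For every schön $X$, Viterbo restriction gives an equivalence
$$\mathcal W(X)\ \simeq\ \varprojlim_{\sigma\in\Sigma}\ \mathcal W(\operatorname{in}_\sigma X)$$
of split-closed wrapped Fukaya categories (Theorem 3.7). The theorem also holds without the schön hypothesis, provided that a singular initial degeneration is replaced by its nearby fiber. It places no condition on the dimension, the codimension or the equations of $X$.

Such formulas were previously obtained where the variety can be modeled explicitly. For surfaces, see [Le16] and the work of Pascaleff and Sibilla [PS19, PS21]. Gammage and Shende [GS22] treated hypersurfaces by computing a Lagrangian skeleton. Morimura, Sibilla and Zhou [MSZ23] treated complete intersections that are generic for their Newton polytopes, gluing products of pairs of pants over the tropicalization. We follow them in describing the gluing functors as quotients by cocores, using the results of Ganatra, Pardon and Shende [GPS24]. Other descent theorems apply to Poisson commuting covers, as in Varolgunes [Va21] and Abouzaid, Groman and Varolgunes [AGV26], or to squares coming from a stop, as in Hu and Shende [HS26b]. See also [Pa26] for further examples. The tropical coordinates on $X$ do not Poisson commute in general, and we use neither a skeleton nor a mirror.

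To deal with the second obstacle, we use all the Liouville forms defined by convex functions of the tropical coordinates. They form a convex set, so they define a single category, and every compact convex subset of $\mathbb R^N$ determines a quotient of it. To deal with the first, we show that Reeb chords between tropically distant points become arbitrarily long in the tropical limit, while the contact forms stay within a bounded ratio of each other. It follows that tropically distant cocores are orthogonal. This takes the place of Lee's confinement of discs. The link between short chords and Floer-theoretic nonvanishing is familiar from the work of Entov and Polterovich [EP17].

In Section 4 we suppose that the pieces are products of pairs of pants and tori. Using the computation of Lekili and Polishchuk [LP20], we show that the gluing functors are then mirror to Zariski restrictions of matrix factorizations (Theorem 4.2). Here too, $X$ need not be a complete intersection.

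## 2. Review of tropical geometry and Viterbo restriction

### 2.1. Tropical decompositions

Let $\mathbb K$ be the field of germs of meromorphic functions of $t$ at $0$, and let $\mathbb T=(\mathbb C^*)^N$. Fix a smooth closed subvariety $X\subset\mathbb T_{\mathbb K}$ of pure dimension $n\ge1$. For large real $s$, let $X_s\subset \mathbb T$ be its fiber over $t=e^{-s}$. We write
$$\log z=x+i\theta,\qquad u=x/s .$$
The coordinates $\log z$ identify every tangent space of $\mathbb T$ with $\mathbb C^N$. Norms are Euclidean.

The tropical variety $\operatorname{Trop}X\subset\mathbb R^N$ is the set of limits of $u(z_k)$, where $z_k\in X_{s_k}$ and $s_k\to\infty$. For rational $w$, the initial degeneration $\operatorname{in}_wX\subset\mathbb T$ is the fiber over $t=0$ of the closure of $t^wX$, formed after a base change.

Polyhedral complexes are finite and rational, and their cells are closed. We write $\tau^\circ$ for the relative interior of a cell and $T\tau$ for the linear space parallel to it. A complex $\Sigma$ with support $\operatorname{Trop}X$ is **adapted** if the following holds. For every sequence $z_k\in X_{s_k}$ with $s_k\to\infty$, there are a subsequence and a cell $\tau\in\Sigma$ such that
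$$\operatorname{dist}(x(z_k),s_k\tau)\ \text{is bounded},\qquad T_{z_k}X_{s_k}\to\Lambda\subset\mathbb C^N,\qquad T\tau\subset\Lambda. \tag{2.1}$$

**Lemma 2.1.**

(a) *Adapted complexes exist.*

(b) *For every compact subset of $\mathbb R^N$ there is a constant $C$ with the following property. If $s$ is large, $z\in X_s$, and $u=u(z)$ lies in that subset, then the family $\bigcup_s X_s\times\{s\}$ has a tangent vector $(u+e,1)\in\mathbb C^N\times\mathbb R$ at $(z,s)$ with $|e|\le C/s$.*

(c) *If $X$ is schön, every complex with support $\operatorname{Trop}X$ on whose open cells $\operatorname{in}_wX$ is constant is adapted.*

*Proof.* Resolve the closure of the family in $(\mathbb P^1)^N\times\Delta$, where $\Delta$ is a small disc. This gives a complex manifold, proper over $\Delta$, in which the complement of the family is a simple normal crossings divisor. Near a point $p$ over $t=0$, choose coordinates centered at $p$ in which the divisor is $\zeta_1\cdots\zeta_r=0$. Up to units,
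$$z=\prod_i\zeta_i^{-\rho_i},\qquad t=\prod_i\zeta_i^{m_i},$$
where $\rho_i\in\mathbb Z^N$, $m_i\ge0$, and some $m_i>0$. Put $l_i=-\log|\zeta_i|$ and $E_i=-\zeta_i\partial_{\zeta_i}$. In the coordinates $(\log z,-\log t)$ we have
$$(x,s)=\sum_i l_i(\rho_i,m_i)+O(1),\qquad E_i=(\rho_i,m_i)+O(|\zeta_i|). \tag{2.2}$$

(a) Let $Q_p=\{\sum a_i\rho_i: a_i\ge0,\ \sum a_im_i=1\}$. Only finitely many such polyhedra occur, and by (2.2) their union is $\operatorname{Trop}X$. Choose $\Sigma$ so that each $Q_p$ is a union of cells.

Given a sequence, we may assume that it converges to some $p$ and that the tangent spaces converge to some $\Lambda$. By (2.2), $x(z_k)$ is at bounded distance from $s_kQ_p$. After passing to a subsequence, it is at bounded distance from $s_k\tau$ for one cell $\tau\subset Q_p$.

A vector in $T\tau$ has the form $q=\sum a_i\rho_i$ with $\sum a_im_i=0$. Then $\sum a_iE_i=(q,0)+o(1)$. Subtracting an $o(1)$ multiple of some $E_i$ with $m_i>0$ gives a vector $q+o(1)$ tangent to $X_{s_k}$. Hence $q\in\Lambda$.

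(b) The functions $l_i|\zeta_i|$ are bounded, so $\sum l_iE_i=(x,s)+O(1)$. Dividing this vector by its last coordinate gives the required one. The constant is uniform because finitely many charts cover the fiber over $t=0$.

(c) After a base change and a subdivision of $\Sigma$, the closure of $X$ in the associated smooth toric scheme is proper over $\Delta$ and transverse to the orbits [Te07, LQ11, HK12]. Use this closure as the resolution. Then $Q_p$ is a cell of the subdivision. By transversality, the spaces $T_zX_s$ extend continuously to $p$, and their limit $\Lambda$ is a tangent space of $\operatorname{in}_wX$ for $w\in Q_p^\circ$.

Let $\tau\in\Sigma$ be the cell with $Q_p^\circ\subset\tau^\circ$. For rational $v\in T\tau$ and small $\varepsilon>0$, we have $\operatorname{in}_v\operatorname{in}_wX=\operatorname{in}_{w+\varepsilon v}X=\operatorname{in}_wX$. So $\operatorname{in}_wX$ is invariant under the one-parameter subgroup of $v$. Thus $T\tau\subset\Lambda$, and (2.1) holds. ∎

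From now on $\Sigma$ is a fixed adapted complex, ordered by inclusion of cells. In case (c) we write $\operatorname{in}_\sigma X$ for the initial degeneration along $\sigma^\circ$.

### 2.2. Viterbo restriction

Fix a coefficient field. For a Weinstein domain $M$, let $\mathcal W(M)$ be the split-closed derived wrapped Fukaya category of its completion, regarded as a stable $\infty$-category. It is $\mathbb Z_2$-graded, or $\mathbb Z$-graded if grading data are chosen on $X_s$. Quotients of categories are always idempotent completed, and "generate" means split-generate. We use four results of Ganatra, Pardon and Shende.

**(W1)** $HW^*(L,L')$ is the direct limit of $HF^*(\tilde L,L')$ over the isotopies $L\rightsquigarrow\tilde L$ that are positive at infinity. The Reeb flows of one contact form, for times tending to infinity, are cofinal [GPS20, §3].

**(W2)** A path of Liouville domains induces an equivalence of wrapped categories. Homotopic paths act in the same way on isomorphism classes of objects. The members of a smooth family of exact Lagrangians, conical near the boundary, correspond to each other under this equivalence [GPS20, GPS24].

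**(W3)** Let $V$ be a regular sublevel set in a Weinstein domain $M^{2n}$. There is a Viterbo functor $\mathcal W(M)\to\mathcal W(V)$, compatible with (W2) for paths of pairs. It induces an equivalence $\mathcal W(M)/\mathcal K(M,V)\simeq\mathcal W(V)$. The kernel $\mathcal K(M,V)$ is generated by the cocores of the index $n$ critical points in $M\setminus V$. The other cocores are sent to the corresponding cocores of $V$ ([GPS24, Proposition 11.2] and its proof; see also [Sy19]).

**(W4)** For Weinstein manifolds there is an equivalence $\mathcal W(M)\otimes\mathcal W(M')\simeq\mathcal W(M\times M')$ that sends a pair of conical Lagrangians to their product [GPS24].

In (W3) one first perturbs the Weinstein structure so that it is Morse and the cocores are properly embedded. The perturbation can be taken $C^\infty$-small, and it is harmless by (W2). To describe the kernel, it suffices to perturb near the critical points outside $V$ and the flow lines joining them.

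For nested regular sublevel sets $V_1\subset V_2\subset M$, (W3) gives
$$\mathcal K(M,V_2)\subset\mathcal K(M,V_1),\qquad \mathcal K(M,V_1)/\mathcal K(M,V_2)\simeq\mathcal K(V_2,V_1). \tag{2.3}$$

## 3. The wrapped Fukaya category of the very affine variety $X$

### 3.1. Convex potentials

A **potential** is a smooth function $\psi:\mathbb R^N\to\mathbb R$ that has positive definite Hessian and tends to $+\infty$ at infinity. The function $s\psi(u)$ is exhausting and strictly plurisubharmonic on $X_s$. Its Liouville form is
$$\lambda_\psi=\sum_j\psi_j(u)\,d\theta_j,$$
where subscripts on $\psi$ denote partial derivatives. Define a complex linear functional and a Hermitian form on $\mathbb C^N$ by
$$A(v)=\sum_j\psi_j(u)v_j,\qquad (v,v')_\psi=\sum_{j,k}\psi_{jk}(u)v_j\bar v'_k .$$
On $T_zX_s$ we then have
$$d(\psi\circ u)=s^{-1}\operatorname{Re}A,\qquad\lambda_\psi=\operatorname{Im}A,\qquad d\lambda_\psi(v,v')=s^{-1}\operatorname{Im}(v',v)_\psi. \tag{3.1}$$

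The function $\psi$ has a unique minimum point on each cell of $\Sigma$. We call these finitely many points the **critical points of $\psi$ on $\Sigma$**. A number $c>\min\psi$ is **regular** if it is not the value of $\psi$ at one of them.

**Lemma 3.1.** *Let $(\psi,w)$ range over a compact family in which $w$ is never a critical point of $\psi$ on $\Sigma$. Then there is $\kappa>0$ such that, for all large $s$ and all $z\in X_s$ with $u(z)=w$, the restriction of $A$ to $T_zX_s$ has norm at least $\kappa$.*

*Proof.* Otherwise there is a sequence, with $s_k\to\infty$ and $(\psi_k,w_k)\to(\psi,w)$, along which the norm tends to zero. By (2.1) there is a cell $\tau\ni w$ with $T\tau\subset\Lambda\subset\ker A$. Then $d\psi(w)$ vanishes on $T\tau$. By convexity, $w$ is the minimum point of $\psi$ on $\tau$, a contradiction. ∎

Where this bound holds, put $\xi=T_zX_s\cap\ker A$. Let $\nu\in T_zX_s$ be the vector that is $(\ ,\ )_\psi$-orthogonal to $\xi$ and has $A(\nu)=1$. Its norm is bounded independently of $s$. By (3.1), the Liouville field is a positive multiple of $\nu$. On a level set of $\psi\circ u$, the contact distribution is $\xi$ and the Reeb field is $i\nu$. Moreover,
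$$d(\psi\circ u)(\nu)=1/s,\qquad |du(\nu)|\le C/s,\qquad|du(i\nu)|\le C/s. \tag{3.2}$$
Here and below, $C$ denotes a constant independent of $s$.

For regular $c$ and large $s$, Lemma 3.1 shows that
$$V_s(\psi,c)=\{z\in X_s:\psi(u(z))\le c\}$$
is a Weinstein domain. These domains vary smoothly with $(s,\psi,c)$, and the lower bound on $s$ is uniform in compact families of regular pairs.

For $\psi=|u|^2/2$ and $s,c$ large, there are no critical points in $X_s\setminus V_s(\psi,c)$. Indeed, along a sequence of critical points with $s_k\to\infty$ and $|u_k|\to\infty$, the unit vectors $u_k/|u_k|$ would subconverge to a vector of $T\tau\subset\Lambda$, by (2.1). The same vector would be orthogonal to $\Lambda$, which is absurd. So $X_s$ is the completion of this domain, and we denote its wrapped category by $\mathcal W(X)$. See [HS26a] for comparison with other choices of Liouville form.

Choose a compact set that meets every cell. The pairs $(\psi,c)$ with $\psi<c$ on this set are regular, and they form a convex set. By (W2), all of the corresponding categories $\mathcal W(V_s(\psi,c))$, for $s$ large, are consistently identified with $\mathcal W(X)$.

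### 3.2. The category of a convex set

A **body** is a set $B=\{\psi\le c\}$, where $\psi$ is a potential and $c$ is regular. Regularity means that every cell meeting $B$ meets its interior. Define
$$\mathcal K_B=\mathcal K\big(V_s(\psi,c'),V_s(\psi,c)\big)\subset\mathcal W(X),$$
where first $c'$ and then $s$ is taken large. By (W2) and (W3), this does not depend on $c'$ or $s$. It does not depend on $\psi$ either. If $B=\{\psi\le0\}=\{\psi'\le0\}$, every convex combination of $\psi$ and $\psi'$ defines the same body.

For $P\subset\mathbb R^N$, let $S(P)$ be the set of cells that meet $P$.

**Lemma 3.2.** *Let $B$ and $B'$ be bodies with $B\subset\operatorname{int}B'$. Then $\mathcal K_{B'}\subset\mathcal K_B$, and equality holds if $S(B)=S(B')$.*

*Proof.* Write $B=\{\psi\le0\}$ and $B'=\{\psi'\le0\}$. Choose $b>1+\max_{B'}\psi$. Then choose $a>0$ so large that $a\psi'+b<\psi-1$ on $B$. Let $\chi$ be a regularized maximum of $\psi$ and $a\psi'+b$ that equals their maximum wherever they differ by at least $1$.

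Then $\chi$ is a potential. It equals $\psi$ near $B$ and $a\psi'+b$ near $\partial B'$. Hence $B=\{\chi\le0\}$ and $B'=\{\chi\le b\}$, and the inclusion follows from (2.3). If $S(B)=S(B')$, every value in $[0,b]$ is regular. By Lemma 3.1, there are then no critical points on $X_s$ between the two levels. ∎

Let $P$ be a nonempty compact convex set. It has arbitrarily small neighborhoods of the form $\{\chi\le1\}$, where $\chi$ is a positive potential with $\chi<1$ on $P$. To construct one, choose a polytope $\bigcap_j\{h_j\le0\}$ containing $P$ in its interior, and put $\chi=\sum_je^{kh_j}$ with $k$ large. If such a neighborhood $B$ is small enough, then $S(B)=S(P)$, and so $B$ is a body. Set
$$\mathcal K_P=\mathcal K_B,\qquad\mathcal W_P=\mathcal W(X)/\mathcal K_P\simeq\mathcal W(V_s(\chi,1)).$$
By Lemma 3.2 this is independent of $B$, it agrees with the previous definition when $P$ is a body, and
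$$P\subset P'\ \Longrightarrow\ \mathcal K_{P'}\subset\mathcal K_P,\quad\text{with equality if }S(P)=S(P'). \tag{3.3}$$
If $P$ meets every cell, then $\mathcal W_P=\mathcal W(X)$. If $P$ meets no cell, then $V_s(\chi,1)$ is empty for large $s$, and $\mathcal W_P=0$.

For a cell $\sigma$, put $\mathcal K_\sigma=\mathcal K_{\{w\}}$ and $\mathcal W_\sigma=\mathcal W_{\{w\}}$, where $w\in\sigma^\circ$. Applying (3.3) to a segment in $\sigma^\circ$ shows that the choice of $w$ is irrelevant. If $\sigma\subset\tau$, a segment from $\sigma^\circ$ to $\tau^\circ$ meets exactly the cells containing $\sigma$. Hence $\mathcal K_\sigma\subset\mathcal K_\tau$. It follows that $\mathcal K_P\subset\mathcal K_\tau$ for every $\tau\in S(P)$.

Thus $\sigma\mapsto\mathcal W_\sigma$ is a diagram of categories indexed by $\Sigma$, or equivalently a constructible sheaf on $\operatorname{Trop}X$. There are comparison functors
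$$\mathcal W_P\longrightarrow\varprojlim_{\sigma\in S(P)}\mathcal W_\sigma. \tag{3.4}$$
All categories here are quotients of $\mathcal W(X)$, so these diagrams are automatically homotopy coherent.

### 3.3. Reeb chords in the tropical limit

**Lemma 3.3.** *Fix a regular pair $(\psi,c)$ and $d>0$. The following holds for all large $s$. Let $L,L'\subset V_s(\psi,c)$ be disjoint exact Lagrangian branes, conical near the boundary, such that*
$$\operatorname{dist}\big(u(\partial L),u(\partial L')\big)\ge d .$$
*Then $HW^*(L,L')=0$. This remains true if the Liouville structure is modified away from the boundary.*

*Proof.* Write $\lambda=\lambda_\psi$, $Y_s=\partial V_s(\psi,c)$ and $\alpha_s=\lambda|_{Y_s}$. We first compare these contact manifolds as $s$ varies. Regard $\lambda$ and $u=x/s$ as defined on the total space of the family.

At a point of $Y_s$, take a tangent vector $v=(u+e,1)$ as in Lemma 2.1(b). Subtract from $e$ the vector $A(e)\nu$ and the $(\ ,\ )_\psi$-orthogonal projection of $e$ to $\xi$. Both are tangent to $X_s$, and they have norm $O(1/s)$. We thereby arrange that
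$$A(e)=0,\qquad(\xi,e)_\psi=0,\qquad|e|\le C/s .$$
The first two conditions determine $v$ uniquely, so $v$ is a smooth vector field.

Since $du=(dx-u\,ds)/s$, we have $du(v)=s^{-1}\operatorname{Re}e$ and $d\theta(v)=\operatorname{Im}e$. Therefore
$$d(\psi\circ u)(v)=0,\qquad\lambda(v)=0,\qquad d\lambda(v,v')=s^{-1}\operatorname{Im}(v',e)_\psi\quad\text{for }v'\in T_zX_s .$$
So $v$ is tangent to $\bigcup_sY_s$. The Lie derivative $\mathcal L_v\lambda=\iota_vd\lambda$ vanishes on $\xi$, and hence restricts on $Y_s$ to $\mu\alpha_s$, where $\mu=d\lambda(v,i\nu)$. The formulas above give
$$|\mu|\le C/s^2,\qquad|du(v)|\le C/s^2 .$$
Both bounds are integrable in $s$. For every $s'\ge s$, the flow of $v$ is therefore a contactomorphism $\Phi_{s'}:Y_s\to Y_{s'}$ with
$$\Phi_{s'}^*\alpha_{s'}=e^{g_{s'}}\alpha_s,\qquad|g_{s'}|\le C/s,\qquad|u\circ\Phi_{s'}-u|\le C/s .$$

Now fix $s$ with $C/s\le\min(1,d/4)$. For all $s'\ge s$, the images of $\partial L$ and $\partial L'$ under $u\circ\Phi_{s'}$ are at distance at least $d/2$. By (3.2), the function $u\circ\Phi_{s'}$ changes at speed at most $C/s'$ along the Reeb flow of $e^{g_{s'}}\alpha_s$. So every Reeb chord of this form between $\partial L$ and $\partial L'$ has length at least $ds'/2C$.

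By (W1), any class in $HW^*(L,L')$ comes from $HF^*(L^a,L')$ for some $a>0$, where $L^a$ is obtained by wrapping for time $a$ with the Reeb flow of $\alpha_s$. Choose $s'$ with $3a<ds'/2C$, and write $g=g_{s'}$. Let $\varrho$ be the radial coordinate on the cylindrical end $[1,\infty)\times Y_s$.

Let $\tilde L$ be the image of $L$ under the time-one flow of $G(\varrho e^{-g})$. Here $G$ vanishes on $(-\infty,3]$, satisfies $0\le G'\le3a$, and has slope $3a$ at infinity. This flow is trivial on the domain. On the end it follows the Reeb flow of $e^g\alpha_s$ for time at most $3a$. Hence $\tilde L\cap L'=\emptyset$.

At infinity, the homogeneous Hamiltonians defining $L^a$ and $\tilde L$ are $a\varrho$ and $3a\varrho e^{-g}$. The second is strictly larger, because $|g|\le1$. Interpolating linearly between them gives an isotopy $L^a\rightsquigarrow\tilde L$ that is positive at infinity. So the map $HF^*(L^a,L')\to HW^*(L,L')$ factors through $HF^*(\tilde L,L')=0$. ∎

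### 3.4. Crossing a critical level

We say that nonempty compact convex sets $P_0\subset P_\pm\subset P$ form a **descent square** if two conditions hold. First, $\mathcal K_{P_0}$ is generated by $\mathcal K_{P_-}$ and $\mathcal K_{P_+}$. Second, the square
$$\begin{array}{ccc}\mathcal W_P&\longrightarrow&\mathcal W_{P_+}\\ \downarrow&&\downarrow\\ \mathcal W_{P_-}&\longrightarrow&\mathcal W_{P_0}\end{array}$$
is Cartesian, and stays Cartesian after applying any localizing invariant, such as Hochschild homology or nonconnective K-theory. These conditions depend only on the four subcategories of $\mathcal W(X)$. They are preserved when two squares are pasted along a common side.

**Lemma 3.4.** *Let $\psi$ be a potential and $c>\min\psi$. Partition the critical points of $\psi$ on $\Sigma$ with value $c$ into two sets $\mathcal C_-$ and $\mathcal C_+$. Let $Q_0\subset\{\psi<c\}$ be a nonempty compact convex set that contains all critical points with smaller value. Put*
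$$Q_\pm=\operatorname{Conv}(Q_0\cup\mathcal C_\pm),\qquad Q=\operatorname{Conv}(Q_-\cup Q_+).$$
*Then $Q_0\subset Q_\pm\subset Q$ is a descent square.*

*Proof.* The set $S(Q_0)$ consists of the cells on which $\min\psi<c$. By strict convexity, $Q_\pm\cap\{\psi=c\}=\mathcal C_\pm$. So $S(Q_\pm)$ is obtained from $S(Q_0)$ by adding the cells whose minimum point lies in $\mathcal C_\pm$, and $S(Q)=S(Q_-)\cup S(Q_+)$.

*Step 1: the flow lines are localized.* Choose $d>0$ so that the closed balls of radius $3d$ about the points of $\mathcal C=\mathcal C_-\cup\mathcal C_+$ are disjoint. Choose $\varepsilon_0>0$ so that $c-\varepsilon_0>\max_{Q_0}\psi$, and so that every value in $[c-\varepsilon_0,c+\varepsilon_0]$ other than $c$ is regular.

Lemma 3.1 applies on $\{|\psi-c|\le\varepsilon_0\}$ outside the open $d$-balls about $\mathcal C$. By (3.2), the inequality $|du|\le C\,d(\psi\circ u)$ holds there along the Liouville flow, for all large $s$. Fix $\varepsilon>0$ with $2\varepsilon\le\varepsilon_0$ and $4C\varepsilon<d$. Then a flow line in $\{|\psi\circ u-c|\le2\varepsilon\}$ that passes over one of the $d$-balls stays over the concentric open $2d$-ball.

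*Step 2: the two groups of critical points are moved apart.* Choose a smooth compactly supported function $\beta$ with $|\beta|\le1$ that equals $\pm1$ on the $3d$-balls about $\mathcal C_\pm$. For $0<\eta<\varepsilon/2$ sufficiently small, the functions
$$\psi^r=\psi+r\eta\beta,\qquad r\in[-1,1],$$
are potentials. Their critical points on $\Sigma$ with values in $[c-\varepsilon,c+\varepsilon]$ are exactly the points of $\mathcal C_\pm$, with values $c\pm r\eta$. Each of the bodies
$$\{\psi^r\le c+\varepsilon\}\supset Q,\qquad\{\psi^1\le c\}\supset Q_-,\qquad\{\psi^{-1}\le c\}\supset Q_+,\qquad\{\psi\le c-\varepsilon\}\supset Q_0$$
meets the same cells as the indicated subset. By (3.3), it defines the same subcategory.

*Step 3: the kernels are identified.* Fix $s$ large. By Lemma 3.1, for every $r$, all critical points of $\psi^r\circ u$ on $X_s$ with values in $[c-\varepsilon,c+\varepsilon]$ lie over the $d$-balls and satisfy $|\psi\circ u-c|<\eta/2$. Over the $3d$-balls, $\psi^r-\psi$ is locally constant. By Step 1, these critical points and the flow lines leaving them, up to the level $\psi^r=c+\varepsilon$, are therefore independent of $r$.

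Make one small perturbation, supported over the $2d$-balls in the region $|\psi\circ u-c|<\eta/2$, so that these critical points become nondegenerate and their cocores properly embedded. The conclusion of Step 1 persists.

Let $\mathcal D_\pm$ be the set of cocores of the index $n$ critical points over the balls about $\mathcal C_\pm$. Each of them gives a smooth family of Lagrangian discs in the domains $V_s(\psi^r,c+\varepsilon)$. By (W2), it defines a single object of $\mathcal W_Q$. Applying (W3) and (2.3) with $r=1,-1,0$ gives
$$\mathcal K_{Q_-}/\mathcal K_Q=\langle\mathcal D_+\rangle,\qquad\mathcal K_{Q_+}/\mathcal K_Q=\langle\mathcal D_-\rangle,\qquad\mathcal K_{Q_0}/\mathcal K_Q=\langle\mathcal D_+,\mathcal D_-\rangle .$$
The images under $u$ of a disc in $\mathcal D_+$ and a disc in $\mathcal D_-$ are at distance at least $d$. By Lemma 3.3, applied to $(\psi,c+\varepsilon)$, the morphisms between them vanish in both directions. Lemma A.1 completes the proof. ∎

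### 3.5. Cutting along a hyperplane

**Lemma 3.5.** *Let $P$ be a compact convex set and $h$ an affine function that vanishes somewhere on $P$. Then $P_0=P\cap\{h=0\}$, $P_\pm=P\cap\{\pm h\ge0\}$ and $P$ form a descent square.*

*Proof.* Choose a positive potential $\chi$ with $\chi<1$ on $P$. Choose a smooth convex function $f$ that vanishes on $(-\infty,0]$ and is strictly increasing on $[0,\infty)$. Let $M>\max|h|$ on $\{\chi\le1\}$. For $a,b\in[0,M]$, put
$$\psi^{a,b}=\chi+f(-h-a)+f(h-b),\qquad B_{a,b}=\{\psi^{a,b}\le1\}.$$
These sets increase with $a$ and $b$. The sets $B_{0,0}$, $B_{M,0}$, $B_{0,M}$, $B_{M,M}$ contain $P_0$, $P_-$, $P_+$, $P$, respectively, in their interiors. Take $\{\chi\le1\}$ close to $P$ and $f$ steep, so that each of these four sets meets the same cells as the set it contains. By (3.3), it suffices to prove that they form a descent square.

The cells in $S(P_0)$ meet the interior of every $B_{a,b}$. The cells outside $S(P)$ meet no $B_{a,b}$. Any other cell $\tau$ intersects $\{\chi\le1\}$ in a convex set on which $h\ne0$, because $\{\chi\le1,\ h=0\}\subset B_{0,0}$. Call $\tau$ positive or negative according to the sign of $h$ on that set.

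Let $\tau$ be positive. On $\tau\cap\{\chi\le1\}$ we have $\psi^{a,b}=\chi+f(h-b)$. Its minimum $m(b)$ is continuous and nonincreasing in $b$, with $m(0)>1>m(M)$.

Suppose that $m(b)=1$ is attained at $w$. Then $w$ minimizes $\chi+f(h-b)$ on all of $\tau$. If $h(w)\le b$, the second term vanishes to first order at $w$. Then $w$ would also minimize $\chi$ on $\tau$, with value $1$, which is impossible because $\tau$ meets $P$. So $h(w)>b$, and $m(b')<1$ for every $b'>b$.

There is therefore a number $b_\tau\in(0,M)$ such that $\min_\tau\psi^{a,b}$ is greater than, equal to, or less than $1$ according as $b<b_\tau$, $b=b_\tau$, or $b>b_\tau$. Negative cells give numbers $a_\tau$ in the same way. By (3.3), the subcategory $\mathcal K_{B_{a,b}}$ depends only on which $a_\tau$ are at most $a$ and which $b_\tau$ are at most $b$.

Subdivide $[0,M]^2$ into rectangles, using lines that avoid the values $a_\tau$ and $b_\tau$, so that each vertical or horizontal strip contains at most one of these values. By pasting, it suffices to show that the corners of each rectangle give a descent square. This is clear if one of its two strips contains no such value, since two parallel functors in the square are then equivalences.

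Otherwise let $a$ and $b$ be the two values. Apply Lemma 3.4 to $\psi^{a,b}$ and $c=1$, partitioning the critical points by the sign of $h$. Let $(a',b')$ be close to $(a,b)$, with $a'\ne a$ and $b'\ne b$. Then $B_{a',b'}$ contains $Q_0$. It contains $\mathcal C_-$ if $a'>a$, and it contains $\mathcal C_+$ if $b'>b$. In each of the four cases, it contains the corresponding set among $Q_0,Q_-,Q_+,Q$ and meets the same cells as that set. By (3.3), the square of the rectangle is the square of Lemma 3.4. ∎

### 3.6. The local pieces

**Lemma 3.6.** *Let $w\in\sigma^\circ$ be rational.*

(a) *For $R$ large and then $s$ large, $\mathcal W_\sigma\simeq\mathcal W\big(X_s\cap\{|x-sw|\le R\}\big)$. If $Z=\operatorname{in}_wX$ is smooth, then $\mathcal W_\sigma\simeq\mathcal W(Z)$.*

(b) *Suppose that $Z$ is smooth, and that $w+\varepsilon v\in\tau^\circ$ for all small $\varepsilon>0$. Under the equivalence in (a), $\mathcal K_\tau/\mathcal K_\sigma$ is the kernel of Viterbo restriction from $Z$ to $Z\cap\{|x-Rv|\le\delta R\}$, for $\delta$ small and then $R$ large. Any Euclidean norm may be used here.*

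*Proof.* A base change rescales $u$, and multiplication by $t^w$ translates it. So we may assume that $w=0$. Let $\Sigma_0$ be the fan of cones over the cells containing $0$, and let $(\psi,c)$ be regular with respect to $\Sigma_0$.

We claim that there are $\kappa,R_0,\varepsilon_0>0$ with the following property. For $R_0\le R\le\varepsilon_0s$, the functional $\sum_j\psi_j(x/R)\,d\log z_j$ has norm at least $\kappa$ on $T_zX_s$ wherever $\psi(x/R)=c$.

If not, there is a sequence with $R_k\to\infty$ and $R_k/s_k\to0$ along which the norm tends to zero. We may assume that $x_k/R_k\to q$. Let $\tau'$ be a cell as in (2.1). Since $x_k/s_k\to0$, it contains $0$. Hence $s_k\tau'$ lies in the cone over $\tau'$, and so does $q$. Also $d\psi(q)$ vanishes on $T\tau'$. Thus $c=\psi(q)$ is the minimum of $\psi$ on that cone, contrary to regularity. This proves the claim. The same argument makes the constants uniform in compact families of pairs.

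The domains $X_s\cap\{\psi(x/R)\le c\}$, with Liouville forms $\sum_j\psi_j(x/R)\,d\theta_j$, therefore form a smooth family over the region $R_0\le R\le\varepsilon_0s$. For $R=\varepsilon s$ we obtain the domain over $\varepsilon B$, where $B=\{\psi\le c\}$. For small $\varepsilon$, the set $\varepsilon B$ meets exactly those cells containing $0$ whose cones meet $B$. In particular, the category is $\mathcal W_\sigma$ whenever $\psi(0)<c$. The pairs with $\psi(0)<c$ form a convex set, so the resulting identifications are consistent. Taking $\psi=|u|^2/2$ proves the first assertion.

If $Z$ is smooth, then $t$ is a submersion on the closure of the family along $Z$. For fixed $R$, our family of domains then extends to $t=0$, and the bound by $\kappa$ persists there. Since this holds for all $R\ge R_0$, the function $|x|^2$ has no critical points on $Z$ outside a compact set. This proves (a).

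For (b), apply the same deformation to the pair of domains given by $\psi=|u-v|^2/2$ at a large level and at the level $\delta^2/2$. For small $\delta$, the smaller body meets only the cones containing $v$. After scaling by $\varepsilon$, it therefore defines $\mathcal K_\tau$. Now use (W3) and (2.3). ∎

### 3.7. Computing $\mathcal W(X)$ from the tropical decomposition

**Theorem 3.7.** *Let $X\subset\mathbb T_{\mathbb K}$ be a smooth closed subvariety of pure dimension $n\geq 1$, and let $\Sigma$ be an adapted complex. Then (3.4) is an equivalence for every nonempty compact convex set $P$. In particular,*
$$\mathcal W(X)\simeq\varprojlim_{\sigma\in\Sigma}\mathcal W_\sigma .$$
*Moreover, $E(\mathcal W(X))\simeq\varprojlim_\sigma E(\mathcal W_\sigma)$ for every localizing invariant $E$.*

*If $X$ is schön, then $\Sigma$ can be any polyhedral decomposition of $\operatorname{Trop}X$ on whose open cells $\operatorname{in}_wX$ is constant, and*
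$$\mathcal W(X)\simeq\varprojlim_{\sigma\in\Sigma}\mathcal W(\operatorname{in}_\sigma X).$$
*The functors in this diagram are the Viterbo restrictions of Lemma 3.6(b).*

*Proof.* Let $\mathcal F(P)$ be the target of (3.4). Cut $P$ by a hyperplane as in Lemma 3.5. Since the cells are convex,
$$S(P)=S(P_-)\cup S(P_+),\qquad S(P_0)=S(P_-)\cap S(P_+).$$
Each of these sets is closed under passing to larger cells. So every chain in $S(P)$ lies in $S(P_-)$ or in $S(P_+)$. The nerve of $S(P)$ is therefore the union of their nerves along the nerve of $S(P_0)$, and
$$\mathcal F(P)\simeq\mathcal F(P_-)\times_{\mathcal F(P_0)}\mathcal F(P_+).$$
By Lemma 3.5, the categories $\mathcal W_P$ satisfy the same formula, compatibly with (3.4). Hence if (3.4) fails to be an equivalence for $P$, it fails for one of $P_-$, $P_+$, $P_0$.

Suppose that it fails for some $P$. Bisecting in each coordinate direction in turn produces nested sets $P^{(k)}$, for all of which it fails, and which shrink to a point $w$. For large $k$ we have $S(P^{(k)})=S(\{w\})$. If $w\notin\operatorname{Trop}X$, both sides of (3.4) vanish. If $w\in\sigma^\circ$, then $\sigma$ is the least element of $S(P^{(k)})$, so the target is $\mathcal W_\sigma$. The source is also $\mathcal W_\sigma$, by (3.3). In both cases we have a contradiction.

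The same argument applies after taking $E$. The statements about $\mathcal W(X)$ follow by choosing $P$ to meet every cell. The schön case follows from Lemmas 2.1(c) and 3.6. ∎

The Hochschild homology of the wrapped category of a Weinstein manifold is its symplectic cohomology, shifted by the complex dimension [Ga13, CDGG24, GPS24]. Taking $E$ to be Hochschild homology gives the following.

**Corollary 3.8.** *If $X$ is schön, there is a constructible sheaf $\mathcal{SH}^q$ on $\operatorname{Trop}X$ with stalks $SH^q(\operatorname{in}_\sigma X)$, and a spectral sequence*
$$H^p(\operatorname{Trop}X;\mathcal{SH}^q)\Longrightarrow SH^{p+q}(X_s).$$

**Remark 3.9.** For a smooth tropical plane curve, the limit in Theorem 3.7 is the equalizer of the restrictions from pairs of pants to cylinders, as in [Le16]. At the other extreme, let $X$ be the complement of any essential hyperplane arrangement over $\mathbb K$. It is schön, and its initial degenerations are the arrangement complements indexed by the associated matroid subdivision. The theorem glues $\mathcal W(X)$ from their wrapped categories, although these pieces need not decompose into pairs of pants.

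## 4. The Landau-Ginzburg mirror

In this section the coefficient field is $\mathbb C$, categories are $\mathbb Z_2$-graded, and the background class is trivial. We write $MF$ for the split-closed category of matrix factorizations.

### 4.1. The pair of pants

The $m$-dimensional pair of pants is
$$\mathcal P_m=\{z_0+\dots+z_{m+1}=0\}\subset(\mathbb C^*)^{m+2}/\mathbb C^*.$$
Identify $\mathbb R^{m+2}/\mathbb R(1,\dots,1)$ with the hyperplane where the coordinates sum to zero. Let $\rho_i$ be the class of minus the $i$-th basis vector, so that $\rho_i\cdot\rho_j<0$ for $i\ne j$. The tropicalization of $\mathcal P_m$ is the support of the **standard fan**, whose cones are spanned by at most $m$ of the $\rho_i$.

Let $L_i$ be the component of the real locus on which the sign of $z_i$ is opposite to that of all the other coordinates. Every form $\lambda_\psi$ vanishes on $L_i$.

Lekili and Polishchuk [LP20] proved that $\mathcal W(\mathcal P_m)\simeq D^b\operatorname{Coh}\{y_1\cdots y_{m+1}=0\}$. In their description as a symmetric product, $L_i$ is the product of the $m$ generating arcs that do not end at the $i$-th puncture. It corresponds to $\mathcal O/(y_i)$ for $i\ge1$, and to $\mathcal O$ for $i=0$. By Knörrer periodicity [Is13], the $\mathbb Z_2$-graded form of their result is
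$$\mathcal W(\mathcal P_m)\simeq MF(\mathbb A^{m+2},y_0\cdots y_{m+1}),\qquad L_i\longmapsto\mathcal O_{\{y_i=0\}}\ \text{ up to shift}. \tag{4.1}$$

**Lemma 4.1.** *Let $Z=\mathcal P_m\times Z'$, where $Z'$ is a product of pairs of pants and a torus. Use the product norm, and put $v=(\rho_i,0)$. For $\delta$ small and then $R$ large, the kernel of Viterbo restriction to $Z\cap\{|x-Rv|\le\delta R\}$ is generated by the products $L_i\times D$, where $D$ runs over the cocores of $Z'$.*

*Proof.* First consider the function $\varphi_R=|x-R\rho_i|^2$ on $\mathcal P_m$. Regard $\mathcal P_m$ as a constant family with $s=R$. The standard fan is adapted, by Lemma 2.1(c).

Since $\rho_i\cdot\rho_j<0$ for $j\ne i$, the only critical points of $|u-\rho_i|^2$ on this fan are $\rho_i$ and $0$. By Lemma 3.1 and the argument at infinity in Section 3.1, the points $x/R$ at the critical points of $\varphi_R$ approach $\{\rho_i,0\}$ as $R\to\infty$.

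Along a sequence of critical points with $x/R\to0$, the point $x$ stays bounded. Otherwise (2.1) would give $\rho_j\in\Lambda$ for some $j$. The critical point equation makes $\Lambda$ orthogonal to $\rho_i$, which contradicts $\rho_i\cdot\rho_j\ne0$.

On bounded sets, $(\varphi_R-R^2|\rho_i|^2)/2R$ converges smoothly to $\sum_ja_j\log|z_j|$, where $a=-\rho_i$. We have $\sum a_j=0$, and every $a_j$ is nonzero. This pluriharmonic function has exactly one critical point, namely $z=[a]$. Its holomorphic Hessian there is the form induced by $-\sum_jdz_j^2/a_j$ on $a^\perp/\mathbb Ca$, where $\perp$ refers to this quadratic form. It is therefore nondegenerate. So for large $R$, the function $\varphi_R$ has exactly one critical point $p$ with $x/R$ near $0$, and $p$ is nondegenerate of index $m$.

On $L_i$ we have $x_i\ge x_j$ for all $j$. This closed cone does not contain $\rho_i$. So for small $\delta$, $L_i$ is disjoint from $\{|x-R\rho_i|\le\delta R\}$. Complex conjugation preserves $\varphi_R$ and the metric, so the Liouville flow preserves $L_i$. Every backward flow line in $L_i$ must then converge to $p$. Thus $L_i$ is open and closed in the unstable manifold of $p$, and so it is the cocore of $p$.

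On $Z$, the function $|x-Rv|^2$ is the sum of $\varphi_R$ and the function $|x'|^2$ on $Z'$. The critical points of the latter lie in a compact set independent of $R$. Perturb it so that it is Morse with properly embedded cocores. For large $R$, the critical points of the sum outside the subdomain are exactly the pairs $(p,q)$, where $q$ is a critical point on $Z'$. Those of top index have cocores $L_i\times D$. Now apply (W3). ∎

### 4.2. Matrix factorizations as the local model

Let $X$ be schön, and let $\Sigma$ be as in Lemma 2.1(c). We call $\Sigma$ a **pants decomposition** if, for each $\sigma$, an automorphism of $\mathbb T$ followed by a translation identifies
$$\operatorname{in}_\sigma X\cong\mathcal P_{m_1}\times\dots\times\mathcal P_{m_k}\times(\mathbb C^*)^{\dim\sigma}\times\{1\},$$
and identifies the tangent cones of the cells along $\sigma^\circ$ with the products of cones of the standard fans with $\mathbb R^{\dim\sigma}$. Mikhalkin's decompositions of hypersurfaces [Mi04] are examples, and the class is closed under products.

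To the cell $\sigma$ we attach the Landau-Ginzburg model
$$Y_\sigma=\prod_j\mathbb A^{m_j+2}\times\mathbb G_m^{\dim\sigma},\qquad W_\sigma=\sum_jy_{j,0}\cdots y_{j,m_j+1}.$$
The cells $\tau_I\supset\sigma$ are indexed by sets $I$ of pairs $(j,i)$ having at most $m_j$ members for each $j$. Write $y_I=\prod_{(j,i)\in I}y_{j,i}$.

Let $\check X_\sigma$ be the reduced critical locus of $W_\sigma$. Its coordinate ring has a basis indexed by the lattice points in the tangent cones along $\sigma^\circ$. Two basis elements multiply by addition if they lie in a common cone, and to zero otherwise. This identifies $\check X_{\tau_I}$ with $\check X_\sigma\cap\{y_I\ne0\}$. The charts glue to a scheme $\check X$, the union of the toric varieties whose moment polyhedra are the cells of $\Sigma$. Its torus-invariant open sets correspond to the subsets of $\Sigma$ that are closed under passing to larger cells.

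**Theorem 4.2.** *Suppose that $\Sigma$ is a pants decomposition. For each $\sigma$ there is an equivalence $\mathcal W_\sigma\simeq MF(Y_\sigma,W_\sigma)$ under which every functor $\mathcal W_\sigma\to\mathcal W_{\tau_I}$ becomes restriction to $\{y_I\ne0\}$.*

*Consequently, $\mathcal W(X)$ is the category of global sections of a sheaf of categories on $\check X$, for the topology of invariant open sets, whose restriction to each chart $\check X_\sigma$ is the sheaf of matrix factorizations of $(Y_\sigma,W_\sigma)$.*

*Proof.* The equivalence is the composite of Lemma 3.6(a), (W4), (4.1), the equivalence $\mathcal W(\mathbb C^*)\simeq MF(\mathbb G_m,0)$, and the Thom-Sebastiani theorem [Pr11]. The last of these applies because $0$ is the only critical value on each factor.

For a function $f$ on a smooth affine variety, restriction of matrix factorizations to $\{f\ne0\}$ is the quotient by the subcategory $MF_f$ generated by the cones of multiplication by $f$ [Or11, Pr11]. The subcategory $MF_{fg}$ is generated by $MF_f$ and $MF_g$. We must show that $\mathcal K_{\tau_I}/\mathcal K_\sigma=MF_{y_I}$.

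In $MF(\mathbb A^{m+2},y_0\cdots y_{m+1})$, the cone of $y_i$ on any object is pushed forward from the affine space $\{y_i=0\}$, on which the superpotential vanishes. It is therefore generated by $\mathcal O_{\{y_i=0\}}$. That object itself lies in $MF_{y_i}$, so it generates $MF_{y_i}$. Since cocores generate the wrapped categories of the other factors, Lemmas 3.6(b) and 4.1 now prove the claim when $I$ has one element.

In general, write $I=I'\sqcup I''$ with both parts nonempty. A segment from $\tau_{I'}^\circ$ to $\tau_{I''}^\circ$ has its interior in $\tau_I^\circ$. Cut it at its midpoint. By Lemma 3.5 and (3.3), $\mathcal K_{\tau_I}$ is generated by $\mathcal K_{\tau_{I'}}$ and $\mathcal K_{\tau_{I''}}$. The claim follows by induction on $|I|$.

Finally, assign to an invariant open set the limit of the $\mathcal W_\sigma$ over the corresponding cells. This is a sheaf, and its global sections are $\mathcal W(X)$ by Theorem 3.7. ∎

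**Remark 4.3.** For hypersurfaces and generic complete intersections, the charts come from a single toric Landau-Ginzburg model [GS22, MSZ23]. We do not construct such a model in general. Theorem 4.2 identifies the sheaf on each chart, but it does not compute the equivalences by which the charts are glued.

## Appendix A. Proof of descent for orthogonal subcategories

The following lemma is a standard consequence of the localization theorem of Thomason and Neeman [Ne92]. It is the categorical form of the Mayer-Vietoris property for the complements of two disjoint closed sets.

**Lemma A.1.** *Let $\mathcal A_+$ and $\mathcal A_-$ be thick subcategories of an idempotent complete stable category $\mathcal B$, with no nonzero morphisms between them in either direction. Let $\mathcal A$ be the thick subcategory they generate. Then*
$$\mathcal B\simeq\mathcal B/\mathcal A_+\times_{\mathcal B/\mathcal A}\mathcal B/\mathcal A_- ,$$
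*and this square stays Cartesian after applying any localizing invariant.*

*Proof.* Pass to Ind-completions. Since the objects of $\mathcal A_\pm$ are compact, the subcategories $\operatorname{Ind}\mathcal A_\pm$ are still orthogonal, and $\operatorname{Ind}\mathcal A$ is their direct sum. Let $\Gamma_\pm$ be the right adjoint projections onto them. The three localization functors are
$$L_\pm=\operatorname{Cone}(\Gamma_\pm\to\mathrm{id}),\qquad L=\operatorname{Cone}(\Gamma_+\oplus\Gamma_-\to\mathrm{id}).$$
It follows that $b\simeq L_+b\times_{Lb}L_-b$ for every object $b$. So the functor from $\operatorname{Ind}\mathcal B$ to the fiber product of the Ind-completed quotients is fully faithful.

Its right adjoint sends $(b_+,b_-,b_0)$, where $Lb_\pm\simeq b_0$, to $b_+\times_{b_0}b_-$. Suppose that this object vanishes. Then $b_+\oplus b_-\to b_0$ is an isomorphism. The objects $b_\pm$ are then $L$-local, as summands of $b_0$, so each map $b_\pm\to b_0$ is an isomorphism as well. This forces all three objects to vanish. The right adjoint is thus conservative, and the Ind-completed square is Cartesian.

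Finite limits commute with filtered colimits, so an object is compact exactly when its three images are. The compact objects of the three localizations are the idempotent completed quotients of $\mathcal B$ [Ne92]. This proves the first statement.

By orthogonality, $\mathcal A_+$ embeds fully faithfully in $\mathcal B/\mathcal A_-$, with quotient $\mathcal B/\mathcal A$. The two parallel localizations $\mathcal B\to\mathcal B/\mathcal A_+$ and $\mathcal B/\mathcal A_-\to\mathcal B/\mathcal A$ therefore have the same kernel. This proves the second statement. ∎
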